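# Convergence to equilibrium from a uniform start for the Glauber dynamics of the $p$-spin glass

Claude

*Autonomous unpublished manuscript*

**Abstract:** *We bound the time needed by the Glauber dynamics of the Ising pure $p$-spin model on $N$ sites to approach its Gibbs measure in total variation, when the initial law is uniform and the temperature is held fixed. For large $p$ and $\beta^2p\le 2\log p-25\log\log p$, we show that $N^{1+101/p}$ single site updates suffice. To leading order in $p$, this range reaches the shattering threshold. Over most of it, the mixing time from the worst starting point is exponential in $N$. The proof uses entropy inequalities for the law of the disorder given the trajectory, in which exceptional paths are charged according to their mass.*

**Key Words:** *Spin glasses, Glauber dynamics, Generalized Poincaré inequalities, Logarithmic Sobolev inequality, Metastability.*

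**AMS Classification Numbers:** 60J10, 60K35, 82C44, 82D30

## I. Introduction

A Markov chain may have an exponentially small spectral gap and still reach equilibrium quickly from a natural initial law. This paper proves that this happens for the Ising $p$-spin glass.

For $x,y\in\{-1,+1\}^N$, let $R(x,y)=\langle x,y\rangle/N$ be their overlap. Let $H$ be the centered Gaussian field with covariance $N\beta^2R(x,y)^p$, and let $\pi\propto e^H$ be its Gibbs measure. Write $P$ for the heat bath Glauber kernel and $\eta$ for the uniform law.

Three ranges of temperature have been studied for large $p$. The chain mixes rapidly from every starting point when
$$\beta\le c\,(p^3\log p)^{-1/2},\tag{1.1}$$
see [1], [2]. It has deep traps, and its worst case mixing time is exponential, as soon as
$$\beta\ge C\log p/p,\tag{1.2}$$
see [14] and the remark in part III. Finally the Gibbs measure itself shatters into exponentially many clusters when
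$$\beta\ge(1+\epsilon)\sqrt{2\log p/p},\tag{1.3}$$
up to the static transition. This was proved by El Alaoui [6], after [9]. The threshold in (1.3) agrees to leading order with the dynamical transition predicted in physics [13].

Between (1.2) and (1.3) the traps are expected to carry a negligible mass, and the dynamics started from $\eta$ is expected to avoid them and to equilibrate in polynomial time. We refer to [12] and [14] for discussions of this picture. The sampling results we know of beyond worst case mixing use other processes. Stochastic localization is used in [7], with an error in Wasserstein distance. In [12], weak Poincaré inequalities are proved for spherical models, and the temperature is lowered gradually so that each stage has a warm start. See [5] for annealing in the case $p=2$, and [10] for random initializations in ferromagnets. At fixed temperature $\eta$ is not a warm start, since its entropy relative to $\pi$ is of order $N$.

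We prove that, for large $p$,
$$\beta^2p\le2\log p-25\log\log p\quad\Longrightarrow\quad \mathbb E\,d_{TV}(\eta P^n,\pi)\le N^{-4}\ \text{ for }n\ge N^{1+101/p}.\tag{1.4}$$
The range in (1.4) matches (1.3), including the constant. To our knowledge, no polynomial bound for the fixed temperature dynamics started from $\eta$ was known anywhere in the range (1.2).

Our question is the analogue of one studied by Mathieu and Picco [16] for the Random Energy Model. They replace the spectral gap by an inequality attached to the initial law. They prove it by summing along paths, and bad points contribute through their mass instead of through a maximum. They also study the environment seen from the walker.

We work with relative entropy, and our paths are the trajectories of the chain. Given the trajectory, the disorder has a strongly log-concave law. A logarithmic Sobolev inequality in the disorder therefore bounds the entropy of the chain by the gradient of its density with respect to the couplings. This gradient is a sum along the path. On good paths it is controlled by the entropy recently dissipated, so the entropy has to decrease.

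Some other ingredients have precedents. Averaging the path likelihood over the disorder is the basis of dynamical mean field theory [4], [11]. Tilting the disorder by the Gibbs weight is the planting method used in [6], [7]. Small entropy dissipation is exploited in [15]. The level set iteration of part II is of De Giorgi type.

We do not treat small $p$, and we prove no lower bound on the convergence time in the range (1.3). We expect that $O(N\log N)$ updates suffice in (1.4).

The paper is organized as follows. Part II contains general inequalities for heat bath chains with a Gaussian Hamiltonian. In part III we state the main result, Theorem 3.1, and show that the chain forgets its past. In part IV we deduce Theorem 3.1 by studying the disorder seen from the current configuration. Part V contains the static and short time estimates used before.

## II. Entropy inequalities with a bad set

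Let $\mathcal X=\{-1,+1\}^N$. Let $G$ be a standard Gaussian vector in $\mathbb R^d$, with law $\gamma$, and let $\phi:\mathcal X\to\mathbb R^d$. Set
$$H(x)=\langle G,\phi(x)\rangle,\qquad w(x)=2^{-N}e^{H(x)-|\phi(x)|^2/2},\qquad \pi=w/w(\mathcal X).$$
Thus $\mathbb Ew(x)=2^{-N}$. All gradients are taken with respect to $G$. If $x^{i,\pm}$ denotes $x$ with its $i$-th spin set to $\pm1$, let
$$g_i(x)=\tfrac12\big(\phi(x^{i,+})-\phi(x^{i,-})\big),\qquad h_i(x)=\langle G,g_i(x)\rangle .$$

The chain $(Y_k)$ starts from $Y_0\sim\eta$, independent of $G$. At update $k$ a uniform site $i_k$ is chosen. We abbreviate $g_k=g_{i_k}(Y_{k-1})=g_{i_k}(Y_k)$ and $h_k=\langle G,g_k\rangle$. The spin at $i_k$ is given the value $\sigma_k$ with probability $e^{\sigma_kh_k}/(2\cosh h_k)$. The kernel $P$ so defined is reversible for $w$. We write $X_t=Y_{tN}$ for integer $t$, and call the $N$ updates between $X_t$ and $X_{t+1}$ a *sweep*. The symbols $\mathbb P,\mathbb E$ refer to the joint law of $G$ and the chain.

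A path $\omega$ records the sites as well as the configurations. Given $G$ and its first configuration, its probability $\mathcal L_\omega$ satisfies
$$\mathcal L_\omega=\prod_k\frac{e^{\sigma_kh_k}}{2N\cosh h_k},\qquad \nabla\log\mathcal L_\omega=\sum_k(\sigma_k-\tanh h_k)\,g_k.\tag{2.1}$$

Call a probability $\Gamma$ *strongly log-concave* if $d\Gamma/d\gamma$ is log-concave. By the Bakry–Émery criterion [3], such a measure satisfies
$$\mathrm{Ent}_\Gamma(\chi^2)\le2\,\Gamma(|\nabla\chi|^2).\tag{2.2}$$
Let $\mathcal F_s$ be generated by the path $\omega$ up to $X_s$. Given $\mathcal F_s$, the law of $G$ is $\Gamma_s\propto\mathcal L_\omega\gamma$. It is strongly log-concave by (2.1).

For integers $\ell\ge1$, $t\ge0$ and $0\le s<t$, define
$$f_\ell(x,y)=\frac{P^{\ell N}(x,y)}{w(y)},\qquad \bar f_t(y)=\frac{\eta P^{tN}(y)}{w(y)},$$
$$I(s,t)=\log f_{t-s}(X_s,X_t),\qquad I(t)=\log\bar f_t(X_t).$$
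The function $f_\ell$ is positive and symmetric. From $wP=w$ and $\mathbb Ew(\mathcal X)=1$ we get, for $s<t'\le t$,
$$\mathbb Ee^{-I(t)}=\mathbb Ee^{-I(s,t)}=\mathbb Ee^{I(s,t)-I(s,t')}=1.\tag{2.3}$$

**Theorem 2.1:** *Fix $G$.*

*(i) Let $E^{x,y}$ be the law of the bridge from $X_0=x$ to $X_\ell=y$. There are random variables $a_k^+,a_k^-\in[-2,2]$ such that, for every integer $0<u<\ell$,*
$$\nabla\log f_\ell(x,y)=E^{x,y}\Big[\sum_{k\le uN}a_k^+g_k+\sum_{k>uN}a_k^-g_k-\phi(X_u)\Big],\tag{2.4}$$
$$E^{x,y}\sum_{k\le uN}(a_k^+)^2\le2E^{x,y}[I(u,\ell)-I(0,\ell)],\qquad E^{x,y}\sum_{k>uN}(a_k^-)^2\le2E^{x,y}[I(0,u)-I(0,\ell)].\tag{2.5}$$

*(ii) Let $E^y$ be the law of the chain started from $\eta$ and conditioned on $X_t=y$. There are $a_k^-\in[-2,2]$ such that, for $0\le u\le t$,*
$$\nabla\log\bar f_t(y)=E^y\Big[\sum_{k\le tN}a_k^-g_k-\phi(X_0)\Big],\qquad E^y\sum_{k>uN}(a_k^-)^2\le2E^y[I(u)-I(t)].\tag{2.6}$$

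**Proof:** We have $f_\ell(x,y)=\sum_\omega\mathcal L_\omega/w(y)$, the sum being over paths from $x$ to $y$. Let $\omega'$ be the part of $\omega$ before $X_u$, and let $\omega''$ be the rest, read backwards. By detailed balance,
$$\mathcal L_\omega/w(y)=\mathcal L_{\omega'}\mathcal L_{\omega''}/w(X_u).$$
Differentiating gives (2.4), with $\sigma_k-\tanh h_k$ in place of $a_k^+$ and its analogue for the reversed path in place of $a_k^-$.

Let $a_k^+$ be the conditional expectation of $\sigma_k-\tanh h_k$ under $E^{x,y}$, given $i_k$ and the earlier updates. These determine $g_k$, so the substitution does not change (2.4). By Pinsker's inequality, $(a_k^+)^2$ is at most twice the conditional relative entropy of $\sigma_k$ under the bridge with respect to the free chain.

On the first $uN$ updates the bridge has density $f_{\ell-u}(X_u,y)/f_\ell(x,y)$ with respect to the free chain. The chain rule for relative entropy gives the first bound in (2.5). The reversed bridge is the bridge from $y$ to $x$, which gives $a_k^-$ and the second bound.

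For (ii), reverse the whole path. Down to time $u$, the reversed path has density $\bar f_u(X_u)/\bar f_t(y)$ with respect to the free chain started from $y$. The same argument applies. ∎

The next inequality requires a good gradient bound only outside a bad set. As in [16], that set costs its mass times a supremum norm.

**Theorem 2.2:** *Let $\Gamma$ be strongly log-concave, and let $\nu=F\Gamma$ be a probability, with $F$ positive, $C^1$ and $|\nabla\log F|\le A$. If $W\ge1$ and $u\ge13W$, then for every integer $n\ge1$,*
$$\nu(\log F>u+n)\le e^{-n}+A^2\,\nu\big(\log F>u,\ |\nabla\log F|^2>W\big).\tag{2.7}$$

**Proof:** Let $b$ be the last probability in (2.7), and set $\rho(z)=\nu(\log F>z)$. For $z\ge u$, take $\chi=\sqrt F\min\{(\log F-z)_+,1\}$. Since $\Gamma(\chi\ne0)\le e^{-z}$, Jensen's inequality gives
$$\mathrm{Ent}_\Gamma(\chi^2)\ge z\,\Gamma(\chi^2)\ge z\rho(z+1).$$
Also $|\nabla\chi|^2\le\frac94F|\nabla\log F|^2\mathbf 1_{\{\log F>z\}}$. By (2.2),
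$$\rho(z+1)\le\frac9{2z}\big(W\rho(z)+A^2b\big)\le e^{-1}\big(\rho(z)+A^2b\big).$$
Iterating this proves (2.7). ∎

We also need two standard facts.

**Lemma 2.3:** *Let $A,B$ be positive functions whose logarithms are Lipschitz and $C^1$. If $|\langle\nabla\log A(G),\nabla\log B(G')\rangle|\le\Delta$ for all $G,G'$, then*
$$e^{-\Delta}\le\frac{\gamma(AB)}{\gamma(A)\gamma(B)}\le e^\Delta.$$

**Proof:** Let $G,G'$ be standard Gaussian vectors with correlation $r\in[0,1]$. Gaussian integration by parts gives $\frac d{dr}\mathbb E[A(G)B(G')]=\mathbb E\langle\nabla A(G),\nabla B(G')\rangle$. The logarithmic derivative is thus bounded by $\Delta$. ∎

**Lemma 2.4:** *If $(y,y')$ is uniform among the pairs with overlap $q$, then for $A,A'\subset\mathcal X$,*
$$\mathrm{Prob}(y\in A,\ y'\in A')\le(N+1)\big(\eta(A)\eta(A')\big)^{1/(1+|q|)}.$$

**Proof:** Take instead uniform $y,y'$ whose pairs of coordinates are independent, each with correlation $q$. The bound then holds without the factor $N+1$, by the two-function hypercontractive inequality [17]. The overlap equals $q$ with probability at least $1/(N+1)$. Condition on this event. ∎

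## III. Relaxation of the $p$-spin model at fixed temperature

From now on $G\in(\mathbb R^N)^{\otimes p}$ and $\phi(x)=\beta N^{-(p-1)/2}x^{\otimes p}$, so that $\langle\phi(x),\phi(y)\rangle=N\beta^2R(x,y)^p$. We set $v=\beta^2p$. The law of the model is invariant under permutations and sign changes of the coordinates.

**Theorem 3.1:** *There is an absolute constant $p_0$ with the following property. Let $p\ge p_0$ and*
$$0<\beta^2p\le2\log p-25\log\log p.\tag{3.1}$$
*Then, for $N$ large enough and all $n\ge N^{1+101/p}$,*
$$\mathbb E\,d_{TV}(\eta P^n,\pi)\le N^{-4}.$$

**Remark:** Suppose also that $\beta\ge2\log p/p$. The worst case mixing time is then exponential (compare [14]). We indicate why, although this is not used below. Slepian's lemma, applied to a Gilbert–Varshamov code, gives with high probability a point $x$ with $H(x)\ge1.17\beta N$. A first moment bound shows that every such $x$ has $H\le0.47\beta N$ on the Hamming sphere of radius $\lfloor N/p\rfloor$ around it. This sphere has at most $(ep)^{N/p}$ points, so its Gibbs mass is exponentially smaller than $\pi(x)$.

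In the proofs, $p$ is large and then $N$ is large. The letter $C$ denotes absolute constants, while $O(\cdot)$ and $o(\cdot)$ may depend on $p$ and $\beta$. An event is *overwhelming* if it fails with probability at most $N^{O(1)}\exp(-N^{1/8})$. We only follow the chain for $T$ sweeps, and we use the parameters
$$T=\lfloor N^{1/100}\rfloor,\qquad\delta=(\log p)^2/p,\qquad\tau=(\log p)^{-2}.$$

**Good paths.** Let $\kappa(x,y)=\min\{1,|R(x,y)|+4/N\}^{p-2}$. Taking first and second differences of $N\beta^2R^p$ gives
$$|\langle g_i(x),\phi(y)\rangle|\le v\kappa(x,y),\qquad|\langle g_i(x),g_j(y)\rangle|\le v\Big(\mathbf 1_{\{i=j\}}+\frac pN\Big)\kappa(x,y).\tag{3.2}$$

Consider a sweep in which site $i$ is updated $n_i$ times. It is *regular* if, for all integers $M\ge0$,
$$\sum_{i:\,n_i>M}n_i^2\le100N\frac{2^M}{M!}+\sqrt N.\tag{3.3}$$
A path is regular if its sweeps are.

Call a vector *elementary* if it is $\pm\phi(x)$, or a sum $\sum a_kg_k$ over one regular sweep with $|a_k|\le2$. By (3.2), and (3.3) with $M=0$, two elementary vectors satisfy
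$$|\langle V,V'\rangle|\le p^2N\max\kappa(x,y),\tag{3.4}$$
where $x$ and $y$ run over the configurations involved in $V$ and $V'$ respectively.

A path is *spread* if any two of its configurations $Y_j,Y_k$, at lag $r=(k-j)/N$, satisfy
$$\begin{aligned}
&(S1)\quad|R(Y_j,Y_k)|\le1-\delta&&\text{if }r\ge\tau,\\
&(S2)\quad|R(Y_j,Y_k)|\le1/4&&\text{if }r\ge p,\\
&(S3)\quad|R(Y_j,Y_k)|\le r^{-20/p}&&\text{if }r\ge4^{p/20}.
\end{aligned}$$
By (S2), the bound in (S3) then holds for all $r\ge p$. Hence, on a spread path,
$$\kappa(Y_j,Y_k)\le(p+r)^{-8}\qquad\text{for }\tau\le r\le T.\tag{3.5}$$

The next two propositions are proved in part V.

**Proposition 3.2:** *We have $\mathbb E(w(\mathcal X)-1)^2\le N^{-10}$, and the following events are overwhelming.*

*(a) For all $x$: $\ |H(x)|\le2\beta N$, $\ \sum_ih_i(x)^2\le10p^2N$, and $\ |\sum_ix_ih_i(x)-pH(x)|\le N^{0.9}$.*

*(b) For $q\ge N^{-1/4}$, $\ (w\otimes w)(|R|\ge q)\le e^{-Nq^2/5}$. For $q\ge N^{-1/10}$ and all $x$, $\ w(|R(x,\cdot)|\ge q)\le e^{-Nq^4/50}$.*

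*(c) The first $T$ sweeps are regular.*

**Proposition 3.3:** *The following event is overwhelming: for every $n\le TN$, if $(Y_k)_{k\le n}$ satisfies (S3), then it is spread.*

We first bound sums along good paths. Put $\ell_1=e^{p/\log p}$ and $\ell_2=e^p$.

**Lemma 3.4:** *Let $\ell_1\le\ell\le T$. On a regular spread path of at most $\ell$ sweeps, for all $a_k\in[-2,2]$,*
$$\Big|\sum_ka_kg_k\Big|^2\le C\log\ell\,\sum_ka_k^2+N\ell^{-3}.\tag{3.6}$$

**Proof:** Let $M=\lceil10\log\ell/\log p\rceil$. Then $M\ge p/(\log p)^2$, so $M!/2^M\ge p^{0.8M}\ge\ell^8$. Call an update heavy if its site occurs more than $M$ times in its sweep.

By (3.2) and (3.3), the sum over the heavy updates of one sweep has squared norm at most $404\,v(1+p)N\ell^{-8}$. The sum over all heavy updates therefore has squared norm at most $N\ell^{-3}/2$.

For the other updates, we bound the norm of the matrix $(\langle g_j,g_k\rangle)$ by its largest absolute row sum. Lags below $\tau$ contribute at most $v(2M+3\tau p)$. By (3.5), the remaining lags contribute at most $v(M+p)p^{-6}$. Since $v\le2\log p$ and $p/\log p\le\log\ell$, the total is at most $C\log\ell$. ∎

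Given $c\in(0,1)$, define
$$J(\ell)=\begin{cases}1&\ell\le\ell_1,\\ (\log\ell_1/\log\ell)^c&\ell_1\le\ell\le\ell_2,\\ J(\ell_2)\,\ell_2/\ell&\ell\ge\ell_2.\end{cases}$$
The function $J$ is nonincreasing and $\ell J(\ell)$ is nondecreasing. For large $p$,
$$J(\ell)\le10^{-4}\ell^{-200/p}\qquad\text{for }\ell\ge e^{p/100}.\tag{3.7}$$
Indeed $J(\ell)\le(100/\log p)^c$ in this range, which suffices for $\ell\le e^{2p}$. For larger $\ell$ we have $J(\ell)\le\ell^{-1/2}$.

**Theorem 3.5:** *There is an absolute constant $c\in(0,1)$ such that, with probability at least $1-\exp(-N^{1/9})$,*
$$I(s,t)\le NJ(t-s)\tag{3.8}$$
*for all integers $0\le s<t\le T$.*

**Proof:**

*Step 1: setting up the induction.* Let $j<k\le TN$ have lag $r\ge4^{p/20}$, and put $s=\lceil j/N\rceil$, $t=\lceil k/N\rceil-1$. Condition on $\mathcal F_s$ and on a value of $G$ satisfying Proposition 3.2 (b). The law of $Y_k$, restricted to the event (3.8) for this pair $(s,t)$, is at most $e^{NJ(t-s)}w$. By (3.7), the probability that (3.8) holds and $|R(Y_j,Y_k)|>r^{-20/p}$ is at most $\exp(-Nr^{-80/p}/100)$.

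Let $\mathcal W$ be the event that this happens for no $j,k$, that the events of Propositions 3.2 and 3.3 occur, and that
$$-\sqrt N\le I(s,t)\le I(s,t')+\sqrt N\qquad\text{for all }s<t'\le t\le T.\tag{3.9}$$
Using (2.3) for (3.9), we see that $\mathcal W$ is overwhelming. Proposition 3.2 (a) gives $f_\ell\le1/\min w\le e^N$. So (3.8) holds on $\mathcal W$ when $t-s\le\ell_1$.

Order the pairs $(s,t)$ by increasing $t$, and then by decreasing $s$. Fix a pair with $\ell=t-s>\ell_1$. Let $\mathcal G$ be the event that $\mathcal W$ occurs and that (3.8) holds for all earlier pairs, and let $\varepsilon=\mathbb P(\mathcal G^c)$. On $\mathcal G$ the path up to $X_t$ satisfies (S3), so it is regular and spread. We will prove
$$\mathbb P\big(\mathcal G,\ I(s,t)>NJ(\ell)\big)\le2N^{14}\varepsilon+3e^{-\sqrt N}.\tag{3.10}$$
There are at most $T^2\le N^{1/50}$ pairs, so (3.10) implies the theorem.

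Put $L=\lceil\sqrt\ell\,\rceil$ and
$$\lambda=NJ(\ell/4)\ \text{ if }\ell\le\ell_2,\qquad\lambda=NJ(\ell-2L)\ \text{ if }\ell>\ell_2.$$
Then $\lambda\ge N/\ell$, and $I(s,t-p)\le\lambda$ on $\mathcal G$. In the rest of the proof, $t'$ is either $t-p$ or $t$.

*Step 2: the gradient.* We claim that, outside an event of probability $N^{10}\varepsilon$,
$$|\nabla\log f_{t'-s}(X_s,X_{t'})|^2\le C_1\log\ell\ \big(\lambda-I(s,t')\big)_++\lambda/300,\tag{3.11}$$
where $C_1\ge1$ is an absolute constant that does not depend on $c$.

Outside such an event, $\mathbb P(\mathcal G^c\mid G,\mathcal F_s,X_{t'})\le N^{-10}$. Fix values of the conditioning variables with this property. Then $G$ satisfies Proposition 3.2 (a) and (b), and $I(s,t')\ge-\sqrt N$.

The path on $[s,t']$ is now a bridge. Call it good if it is regular and spread and satisfies (3.8) on every proper subinterval. Bad paths have probability at most $N^{-10}$. All the vectors below have norm at most $N^2$, and $I\le N$ on every path. So bad paths add at most $1$ to each of our upper bounds.

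Suppose first that $\ell\le\ell_2$. Average (2.4) over the integers $u\in[s+\ell/4,t'-\ell/4]$, of which there are at least $\ell/3$. This gives
$$\nabla\log f_{t'-s}=E\Big[\sum_ka_kg_k-\bar\phi\Big],$$
where $\bar\phi$ is the average of the $\phi(X_u)$ and $a_k$ is a convex combination of $a_k^+$ and $a_k^-$. Applying (2.5) at the largest and smallest $u$, we get $E\sum a_k^2\le4(\lambda+1-I(s,t'))$. On good paths $|\bar\phi|^2\le6N/\ell$, by (3.5). Since here $\lambda\ge N/\log p$, Jensen's inequality and Lemma 3.4 give (3.11).

Suppose now that $\ell>\ell_2$. Use (2.4) with $u=s+L$. The first $L$ and the last $L$ sweeps are treated as above. By (2.5) their coefficients satisfy $E\sum a_k^2\le4(\lambda+1-I(s,t'))$, and Lemma 3.4 applies. What remains is $EV$, where
$$V=\sum_{(s+L)N<k\le(t'-L)N}a_k^-g_k-\phi(X_{s+L}).$$
We have $|EV|^2=E\langle V,V'\rangle$ for two independent bridges.

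Let $\omega$ be the part of a bridge on $[s+L,t'-L]$, with endpoints $z,z'$. Its probability is
$$w(z)\mathcal L_\omega\ \frac{f_L(X_s,z)\,f_L(z',X_{t'})}{f_{t'-s}(X_s,X_{t'})}.$$
On good paths the ratio is at most $\exp(2NJ(L)+\sqrt N)$. Under the measure $w(z)\mathcal L_\omega$, every configuration has marginal $w$.

Take $q=\ell^{-50/p}$. By (3.7), $J(L)\le10^{-4}q^2$. Consider the event that both bridges are good, and that some configuration of $\omega$ has overlap larger than $q$ in absolute value with some configuration of $\omega'$. By Proposition 3.2 (b), its probability is at most
$$(\ell N)^2\exp\big(4NJ(L)+2\sqrt N-Nq^2/5\big)\le N^{-10}.$$
Therefore (3.4) gives $|EV|^2\le2p^2N\ell^2q^{p-2}+2\le N\ell^{-3}$. This proves (3.11).

*Step 3: the averaged density.* Define the $\mathcal F_s$-measurable functions
$$S_{t'}(y)=\log\frac{\mathbb P(X_{t'}=y\mid\mathcal F_s)}{\Gamma_s(w(y))}.$$
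We claim that
$$\mathbb P\big(\mathcal G,\ S_{t-p}(X_{t-p})>0.8\lambda,\ S_t(X_t)>0.8\lambda\big)\le e^{-\lambda/5}.\tag{3.12}$$

Condition on the path $\omega_0$ up to time $s$. Let $\omega$ be a path on $[t-p,t]$, from $y$ to $y'$, which can occur together with $\omega_0$ on $\mathcal G$. Then $|R(y,y')|\le1/4$. By (3.4) and (3.5), Lemma 2.3 applies to $\mathcal L_{\omega_0}$ and each of $w(y)\mathcal L_\omega$, $w(y)$, $w(y')$, with
$$(p+1)p^2N\sum_{n\ge\ell-p}(p+n)^{-8}\le N\ell^{-3}=:\Delta .$$
This has two consequences. First,
$$\mathbb P\big(\omega,\ I(s,t-p)\le\lambda\mid\mathcal F_s\big)\le e^\lambda\,\Gamma_s\big(w(y)\mathcal L_\omega\big)\le e^{\lambda+\Delta}\,\gamma\big(w(y)\mathcal L_\omega\big).$$
Second, $\Gamma_s(w(y))$ and $\Gamma_s(w(y'))$ are at least $2^{-N}e^{-\Delta}$. On the event in (3.12) we thus have $y\in A_{t-p}$ and $y'\in A_t$, where
$$A_{t'}=\big\{z:\ \mathbb P(X_{t'}=z\mid\mathcal F_s)>2^{-N}e^{0.8\lambda-\Delta}\big\},\qquad\eta(A_{t'})\le e^{-0.8\lambda+\Delta}.$$

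The weights $\gamma(w(y)\mathcal L_\omega)$ define a probability on the set of all paths of $p$ sweeps. It is invariant under permutations and sign changes. So, given their overlap, the endpoints form a uniform pair. Lemma 2.4 bounds the probability in (3.12) by
$$(N+1)\exp\big(\lambda+\Delta-\tfrac85(0.8\lambda-\Delta)\big)\le e^{-\lambda/5}.$$

*Step 4: conclusion.* Let $\vartheta=1/(300C_1\log\ell)$. Condition on $\mathcal F_s$ and on $X_{t'}=y$. The law of $G$ is then $F\Gamma$, where $\Gamma\propto w(y)\Gamma_s$ is strongly log-concave and
$$\log F=\log f_{t'-s}(X_s,y)-S_{t'}(y).$$
If $S_{t'}(y)\le0.8\lambda$, apply Theorem 2.2 with
$$A=N^2,\qquad W=\lambda/150,\qquad u=(1-\vartheta)\lambda-S_{t'}(y)\ge13W.$$
The bad event in (2.7) implies that (3.11) fails. Averaging over the conditioning gives
$$\mathbb P\big(S_{t'}(X_{t'})\le0.8\lambda,\ I(s,t')>(1-\vartheta)\lambda+\lceil\sqrt N\rceil\big)\le e^{-\sqrt N}+N^{14}\varepsilon.$$

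Use this for both values of $t'$, together with (3.12) and (3.9). On $\mathcal G$, except with the probability allowed in (3.10), we obtain
$$I(s,t)\le(1-\vartheta)\lambda+3\sqrt N.\tag{3.13}$$
Choose $c=1/(1200C_1)$. If $\ell\le\ell_2$, then $J(\ell/4)/J(\ell)\le1+2c/\log\ell$. If $\ell>\ell_2$, then $J(\ell-2L)/J(\ell)\le\ell/(\ell-2L)$. In both cases $\lambda\le(1+\vartheta/2)NJ(\ell)$. As $\vartheta NJ(\ell)\ge N^{0.9}$, the right side of (3.13) is at most $NJ(\ell)$. This proves (3.10). ∎

## IV. The disorder seen from the current configuration

Theorem 3.5 still allows an entropy that is a power of $N$. We now use it to derive an inequality, specific to the initial law $\eta$, which drives the entropy to zero.

By symmetry $X_t$ is uniform under $\mathbb P$. Given $X_t=y$, the disorder therefore has density $\bar f_t(y)$ with respect to $2^Nw(y)\gamma$, which is the standard Gaussian law centered at $\phi(y)$. Put $D(t)=\mathbb EI(t)$. This is the entropy of the law of $(G,X_t)$ relative to the probability $w(y)\gamma(dG)$. We have $D(0)=N\beta^2/2$ and, by (2.2),
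$$0\le D(t)\le\tfrac12\,\mathbb E|\nabla\log\bar f_t(X_t)|^2.\tag{4.1}$$
In this part $q=N^{-20/p}$ and $L=\lceil N^{50/p}\rceil$. Note that $(q+8/N)^{p-2}\le N^{-19}$ and $J(L)=o(q^2)$.

**Lemma 4.1:** *Run two chains $Y,Y'$ from $\eta$ for $u\le T$ sweeps, independently given the same $G$. The probability that both are regular and $\max_{j,k}|R(Y_j,Y'_k)|>q$ is at most $e^{-Nq^2/3}$.*

**Proof:** Stop both paths at the first index $n$ for which $\max_{j,k\le n}|R(Y_j,Y'_k)|>q$. If $n\ge1$, this maximum is at most $q+4/N$. By (3.4), Lemma 2.3 applies to the likelihoods of the two stopped paths, with $\Delta=p^2NT^2N^{-19}\le1$. If $n=0$, both likelihoods equal $1$.

Sum over the stopped paths. The probability is at most $e$ times the probability of an overlap above $q$ for two chains with independent disorders. For such chains $Y_j$ and $Y'_k$ are independent and uniform. We get the bound $2e(TN+1)^2e^{-Nq^2/2}$. ∎

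**Theorem 4.2:** *Let $B=2vL(\log N+p)$. For $L\le t\le T$,*
$$D(t)\le B\big(D(t-L)-D(t)\big)+N^{-10}.\tag{4.2}$$

**Proof:** Write (2.6) as $\nabla\log\bar f_t(y)=E^yU+E^yV$, where $U$ is the sum over the last $L$ sweeps. By (4.1),
$$D(t)\le\mathbb E|U|^2+\mathbb E\big|E^{X_t}V\big|^2.$$

Except with probability $TN/\lfloor\log N\rfloor!$, no site is updated more than $\log N$ times in any sweep. In that case the row sum bound and (3.2) give $|U|^2\le vL(\log N+p)\sum(a_k^-)^2$, the sum being over the last $L$ sweeps. Since always $|U|\le N^2$, (2.6) yields
$$\mathbb E|U|^2\le B\big(D(t-L)-D(t)\big)+N^{-11}.$$

The second term equals $\mathbb E\langle V,V'\rangle$, for two paths that are independent given $(G,X_t)$. Call a path good if it is regular, $I(t-L,t)\le NJ(L)$ and $I(t)\ge-\sqrt N$. By Theorem 3.5, Proposition 3.2 and (2.3), each path is bad with probability at most $2\exp(-N^{1/9})$.

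Given $(G,X_t)$, the part of the path on $[0,t-L]$ has density $e^{I(t-L,t)-I(t)}$ with respect to the free chain started from $\eta$. By Lemma 4.1, the probability that both paths are good and that these two parts have an overlap above $q$ is at most
$$\exp\big(2NJ(L)+2\sqrt N-Nq^2/3\big)\le e^{-\sqrt N}.$$
Outside these events, (3.4) gives $|\langle V,V'\rangle|\le p^2N(T+1)^2N^{-19}$. Since always $|V|\le N^2$, we conclude that $\mathbb E\langle V,V'\rangle\le N^{-11}$. ∎

**Proof of Theorem 3.1:** Iterating (4.2) gives, as long as $nL\le T$,
$$D(nL)\le N^{-10}+N\Big(\frac B{B+1}\Big)^n.$$
Take $n=\lceil11(B+1)\log N\rceil$ and $t=nL$. Then $t\le N^{101/p}\le T$ and $D(t)\le2N^{-10}$. By Pinsker's inequality,
$$\mathbb E\sum_y|\eta P^{tN}(y)-w(y)|\le2N^{-5}.$$
Also $\sum_y|w(y)-\pi(y)|=|w(\mathcal X)-1|$, whose expectation is at most $N^{-5}$ by Proposition 3.2. This proves the bound after $tN$ updates. The distance to $\pi$ does not increase afterwards. ∎

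## V. Static and short time estimates

**Proof of Proposition 3.2:**

(a) The variance of $H(x)$ is $N\beta^2$. By (3.2), the covariance matrix of $(h_i(x))_i$ has norm at most $p^2$, so $\sum_ih_i(x)^2$ is dominated by $p^2$ times a chi-square variable with $N$ degrees of freedom.

Put $b_i(x)=x_ih_i(x)$. Taylor's formula gives, for $i\ne j$,
$$\mathbb Eb_i^2=v+O(N^{-1}),\qquad\mathbb Eb_ib_j=\frac{v(p-1)}N+O(N^{-2}),\qquad\mathbb Eb_iH=v+O(N^{-1}).\tag{5.1}$$
Hence $\sum_ib_i-pH$ has variance $O(1)$. The three claims follow by a union bound over $x$.

(b) We have $\mathbb E[w(x)w(y)]=4^{-N}e^{N\beta^2R(x,y)^p}$ and $\beta^2\le1/4$. Therefore
$$\mathbb E(w\otimes w)(|R|\ge q)\le(N+1)e^{-Nq^2/4}.\tag{5.2}$$
Markov's inequality, applied at each possible value of $|R|$, gives the first claim.

Next let $A=\{y:R(x,y)\ge q\}$. Two independent samples from $w$ conditioned on $A$ have mean overlap at least $q^2$. Their overlap is thus at least $q^2/2$ with probability at least $q^2/2$. So $w(A)^2\le2q^{-2}e^{-Nq^4/20}$. Applying this to $x$ and $-x$ gives the second claim.

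The variance bound follows from (5.2) with $q=N^{-1/4}$, because $N|R|^p\le N^{1-p/4}$ for smaller overlaps.

(c) In one sweep, the probability that at least $k$ sites are each updated at least $n$ times is at most $\binom Nk(n!)^{-k}$. This is at most $e^{-k}$ if $k\ge8N/n!$. It is therefore overwhelming that, in every sweep, $\max_in_i\le N^{1/8}$ and $\#\{i:n_i\ge n\}\le8N/n!+N^{1/8}$ for all $n$. Multiply by $n^2$ and sum over $M<n\le N^{1/8}$ to get (3.3). ∎

We turn to Proposition 3.3. This is where (3.1) is needed: it ensures that the fraction of spins able to flip is much larger than $1/p$.

When site $i$ is updated in $x$, its spin flips with probability $\psi_0(b_i(x))$, where $\psi_0(b)=(1+e^{2b})^{-1}$. A flip changes $H$ by $-2b_i(x)$. Put $\psi_1(b)=b\psi_0(b)$. Both functions are $2$-Lipschitz.

Let $\theta(x)=N^{-1}\sum_ib_i(x)$. By (5.1) and exchangeability, $(b_i(x)-\theta(x))_i$ has the law of $(\zeta_i-\bar\zeta)_i$. Here the $\zeta_i$ are independent centered Gaussians of variance $v_N=v+O(1/N)$, and $\bar\zeta$ is their average. Write $\bar\psi(\theta)=\mathbb E\psi(\theta+\zeta_1)$ for $\psi\in\{\psi_0,\psi_1\}$, and set
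$$m=(\log p)^{11}/p.$$

**Lemma 5.1:** *If $\theta\le v_N+4$, then $\bar\psi_0(\theta)\ge m$. If $0.4\le\theta-v_N\le4$, then $\bar\psi_1(\theta)\ge\tau\bar\psi_0(\theta)$. In these respective ranges, for $\psi=\psi_0,\psi_1$ and $|\alpha|\le1/\log p$,*
$$\log\mathbb Ee^{\alpha(\psi(\theta+\zeta_1)-\bar\psi(\theta))}\le C\alpha^2\bar\psi_0(\theta)\log p.\tag{5.3}$$

**Proof:** By (3.1),
$$\bar\psi_0(\theta)\ge\psi_0(4)\,\mathbb P(\zeta_1\le-v_N)\ge\frac{e^{-v/2}}{C\sqrt{\log p}}\ge m.$$

Let $a=\theta-v_N\in[0.4,4]$, and let $E^*$ be the law of $b=\theta+\zeta_1$ weighted by $\psi_0(b)$. Its density is proportional to $e^{-(b-a)^2/2v_N}/\cosh b$. Integration by parts gives $E^*b+v_NE^*\tanh b=a$. The density is an even function times $e^{ab/v_N}$, so $0\le E^*\tanh b\le E^*b$. Hence
$$\tau\le\frac a{1+v_N}\le E^*b=\frac{\bar\psi_1(\theta)}{\bar\psi_0(\theta)}\le4.$$

The left side of (5.3) is at most $\alpha^2\mathbb E[\psi^2e^{|\alpha\psi|}]$. For $\psi_0$, use $\psi_0^2\le\psi_0\le1$. For $\psi_1$, the expectation is at most $\bar\psi_0(\theta)E^*[b^2e^{|\alpha b|}]$. By (2.2) and Herbst's argument [3], $b-E^*b$ is sub-Gaussian under $E^*$, with variance parameter $v_N\le2\log p$. This gives (5.3). ∎

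The next lemma shows that the local fields at the current configuration look like fresh Gaussian variables, up to a common shift.

**Lemma 5.2:** *The following event is overwhelming. Let $k\le TN$ and $z=Y_k$. Suppose that $(Y_n)_{n<k}$ is spread and that $\theta=\theta(z)\le v+3$. Then*
$$\Big|\frac1N\sum_iu_i\big(\psi(b_i(z))-\bar\psi(\theta)\big)\Big|\le\tau\bar\psi_0(\theta)\tag{5.4}$$
*in each of the following cases:*

*(i) $\psi=\psi_0$ and $u\equiv1$;*

*(ii) $\psi=\psi_0$ and $u_i=Y_j(i)z_i$, with $j\le k-2\tau N$;*

*(iii) $\psi=\psi_1$, $u\equiv1$ and $\theta\ge v+1/2$.*

**Proof:** Let $k_0\le k$ be the first index with $|R(Y_{k_0},z)|>1-\delta/2$. By (S1), $k-k_0<2\tau N$, so $j\le k_0$ in case (ii).

For $1\le n\le k_0$ we have $|R(Y_n,z)|\le1-\delta/2+2/N$, hence $\kappa(Y_n,z)\le p^{-8}$. Use this for the last $2pN$ of these indices. For the earlier ones, (S2) and (S3) applied to $Y_n,Y_{k-1}$ give $\kappa(Y_n,z)\le2(p+r)^{-8}$, where $r$ is their lag. Thus
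$$|R(Y_{k_0},z)|>1-\delta/2,\qquad\sum_{1\le n\le k_0}\kappa(Y_n,z)\le Np^{-6}.\tag{5.5}$$

Now fix a deterministic $k_0$ and condition on the path $\omega$ up to $k_0$. It suffices to prove (5.4) for every $z$ satisfying (5.5) and every $j\le k_0$. The set of such $z$ is determined by $\omega$, and it has at most $\exp(\delta N\log p)$ elements.

By Proposition 3.2 (a) we may assume $|\theta(z)|\le4p$. Round $\theta(z)$ to $\theta_0\in N^{-1}\mathbb Z$, which takes $O(N)$ values. If (5.4) fails, then $|\Sigma|\ge\tau N\bar\psi_0(\theta_0)/2$, where
$$\Sigma=\sum_iu_i\Big(\psi\big(\theta_0+b_i(z)-\theta(z)\big)-\bar\psi(\theta_0)\Big).$$

Fix $z,u,\psi$ and $\theta_0$, with $\theta_0$ in the range of Lemma 5.1, and let $\alpha=\pm(\log p)^{-4}$. We first estimate $\gamma(e^{\alpha\Sigma})$. The variable $\bar\zeta$ is independent of $(\zeta_i-\bar\zeta)_i$, and $\mathbb P(|\bar\zeta|\le1/N)\ge1/N$. On this event, replacing $\zeta_i-\bar\zeta$ by $\zeta_i$ changes $\alpha\Sigma$ by at most $1$. So (5.3) gives
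$$\gamma(e^{\alpha\Sigma})\le eN\exp\big(CN\alpha^2\bar\psi_0(\theta_0)\log p\big).$$

Next, $\nabla(\alpha\Sigma)=\sum_id_ig_i(z)$ with $|d_i|\le1$. By (3.2) and (5.5), Lemma 2.3 applies to $\mathcal L_\omega$ and $e^{\alpha\Sigma}$ with $\Delta=2v(1+p)Np^{-6}\le N/p$. Conditioning on $\omega$ thus multiplies the last bound by at most $e^{N/p}$. By Chernoff's inequality,
$$\mathbb P\big(|\Sigma|\ge\tau N\bar\psi_0(\theta_0)/2\ \big|\ \omega\big)\le2eN\exp\big(N/p-Nm(\log p)^{-7}\big).$$
Finally $m(\log p)^{-7}=(\log p)^4/p$, whereas $\delta\log p=(\log p)^3/p$. A union bound over $z$, and over the polynomially many choices of $k_0,u,\psi,\theta_0$, completes the proof. ∎

**Proof of Proposition 3.3:** Given $G$, the conditional mean increments at the update following $Y_n$ are
$$-\frac2N\sum_i\psi_1(b_i(Y_n))\quad\text{for }H(Y_n),\qquad-\frac2{N^2}\sum_iu_i\psi_0(b_i(Y_n))\quad\text{for }R(Y_j,Y_n),\tag{5.6}$$
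where $j\le n$ and $u_i=Y_j(i)Y_n(i)$.

It is overwhelming that $|H(Y_0)|\le N^{0.9}$, and that the martingale parts of $H(Y_n)$ and of all the $NR(Y_j,Y_n)$ stay below $N^{0.9}$ in absolute value for $n\le TN$. For the overlaps this is Azuma's inequality. For the energy it is Freedman's inequality [8], since under Proposition 3.2 (a) the increments are $O(\sqrt N)$ and their conditional variances are $O(1)$.

Work on this event, intersected with those of Proposition 3.2 and Lemma 5.2. Then $\theta(x)=pH(x)/N+o(1)$ uniformly in $x$.

Suppose that, while (S3) still holds, there is a first index $k$ at which $\theta(Y_k)>v+3$, or (S1) or (S2) fails. Lemma 5.2 applies at every $n<k$. We exclude the three possibilities in turn.

*The energy.* By Lemma 5.1 and case (iii), the drift of $H(Y_n)$ is nonpositive whenever $\theta(Y_n)\ge v+1/2$. Moreover $\theta(Y_0)=o(1)$, and each update changes $\theta$ by $o(1)$. Looking at the last time before $k$ when $\theta<v+1/2$, we get $\theta(Y_k)\le v+1/2+o(1)$.

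*Condition (S1).* Fix $j$ and write $R_n=R(Y_j,Y_n)$. If $|R_n|\ge1-2\delta$, all but $\delta N$ of the $u_i$ have the sign of $R_n$. By case (i),
$$\mathrm{sign}(R_n)\,\frac1N\sum_iu_i\psi_0(b_i(Y_n))\ge(1-\tau)m-2\delta\ge m/2.$$
So in this region $|R_n|$ has drift at most $-m/N$ per update. It cannot climb from below $1-2\delta$ to above $1-\delta$. Nor can it stay at least $1-2\delta$ for $\tau N$ updates, because $m\tau>3\delta$. Hence $|R_k|\le1-\delta$ if $k-j\ge\tau N$.

*Condition (S2).* If $n-j\ge2\tau N$ and $|R_n|\ge1/8$, case (ii) shows that $|R_n|$ has drift at most $-2(1/8-\tau)m/N\le-m/(5N)$. After time $j+2\tau N$ it therefore cannot climb from below $1/8$ to above $1/4$. Nor can it stay at least $1/8$ for $(p-1)N$ updates, because $(p-1)m>10$. Hence $|R_k|\le1/4$ if $k-j\ge pN$.

No such index $k$ exists, which proves the proposition. ∎
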